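\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem*{assumptionR}{Assumption R}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}

\title{On symplectic pseudo-rotations of Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
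The Conley conjecture is a theorem for Calabi--Yau manifolds: each of their
Hamiltonian diffeomorphisms has infinitely many periodic points. More generally,
Hamiltonian pseudo-rotations are expected to exist only on uniruled manifolds.
We show that both statements fail for arbitrary symplectomorphisms, even of
simply connected K\"ahler manifolds. We construct a symplectomorphism of a simply
connected projective Calabi--Yau threefold with exactly $18$ periodic points, all
of them fixed and nondegenerate for every iterate. Similar maps exist on simply
connected projective manifolds with nef canonical bundle in every dimension at
least three. They can be chosen to have positive metric entropy, although the
manifolds carry no symplectic circle action. The construction glues circle
actions near a toric degeneration of abelian varieties to the monodromies of
loops of rational elliptic surfaces.
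\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Conley conjectured in 1984 that a Hamiltonian diffeomorphism of a torus has
infinitely many periodic points. After the work of Salamon--Zehnder~\cite{SZ}
and Franks--Handel~\cite{FH}, this was proved for tori by Hingston~\cite{Hin} and
for symplectically aspherical manifolds by Ginzburg~\cite{Gin}. It was extended
to Calabi--Yau manifolds by Ginzburg--G\"urel~\cite{GG09} when the symplectic
class is rational, and by Hein~\cite{Hein} in general.

The conclusion is false for an irrational rotation of the sphere, and for a
generic element of any Hamiltonian torus action with isolated fixed points. These
are the basic examples of pseudo-rotations. For us, a \emph{pseudo-rotation} is a
symplectomorphism with a finite, nonzero number of periodic points, all of which
are fixed and are nondegenerate for every iterate. Manifolds with Hamiltonian
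circle actions are uniruled by a theorem of McDuff~\cite{McD}. The following
strong form of a conjecture of Chance and McDuff (see~\cite{GG15}) extends this
principle.

\begin{conjecture}\label{conj:CM}
A closed symplectic manifold admitting a Hamiltonian diffeomorphism with finitely
many periodic points is uniruled.
\end{conjecture}

For pseudo-rotations, results in this direction were obtained by
\c{C}ineli--Ginzburg--G\"urel~\cite{CGG} and Shelukhin~\cite{She}; see
also the recent work of Bai--Shelukhin--Wilkins--Xu~\cite{BSWX}.

Less is known about symplectomorphisms which are not Hamiltonian. The results
closest to ours concern the identity component of the symplectomorphism group.
Bator\'eo~\cite{Bat} gave conditions under which such a map has infinitely many
periodic points. In the other direction, Tolman~\cite{Tol} constructed a
non-Hamiltonian circle action with $32$ fixed points on a closed symplectic
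$6$-manifold, and a generic element of that circle is a pseudo-rotation. Examples
of this kind need $b_1>0$, and by Frankel's theorem~\cite{Fra} the action cannot
preserve a K\"ahler structure.

On a simply connected manifold, every symplectic isotopy is Hamiltonian. What is
left is the behavior of the mapping classes of infinite order. If the Euler
characteristic is nonzero, the Lefschetz formula gives periodic points in every
mapping class, and one can ask whether Conjecture~\ref{conj:CM} is really a
statement about the manifold.

\begin{question}\label{q:main}
Let $(X,\omega)$ be a closed simply connected symplectic manifold with
$\chi(X)\neq0$ which is Calabi--Yau or, more generally, not uniruled. Does every
symplectomorphism of $X$ have infinitely many periodic points?
\end{question}

We do not know a place where this is stated as a conjecture, nor an earlier
answer to it. Our main result is that the answer is negative in every complex
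dimension at least three.

\begin{theorem}\label{thm:main}
For every $n\geq3$ there are a simply connected projective $n$-fold $X$ with nef
canonical bundle, a K\"ahler form $\omega$ on $X$, and a pseudo-rotation $\phi$ of
$(X,\omega)$ with exactly
\[
\chi(X)=3^{n-1}(n-1)!
\]
periodic points, all of which are elliptic. For $n=3$ the canonical bundle is
trivial, so that $X$ is a Calabi--Yau threefold in the strict sense.
\end{theorem}

\begin{corollary}\label{cor:floer}
Let $(X,\omega,\phi)$ be as in Theorem~\ref{thm:main}.
\begin{itemize}
\item[(i)] $(X,\omega)$ is not uniruled and has no nontrivial symplectic circle
action.
\item[(ii)] If $n=3$, the fixed point Floer cohomology $HF^*(\phi^d)$ has
dimension $18$ and even degree for every $d\neq0$, and $\phi$ has infinite order
in $\pi_0\operatorname{Symp}(X,\omega)$.
\end{itemize}
\end{corollary}

Hamiltonian pseudo-rotations are expected to resemble rotations. On projective
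space they satisfy Lagrangian Poincar\'e recurrence, and they are $C^0$-rigid when
the rotation vector is sufficiently Liouville~\cite{GG18}. Our examples need have
neither property, whatever their rotation vector.

\begin{theorem}\label{thm:wild}
In Theorem~\ref{thm:main}, one can arrange that:
\begin{itemize}
\item[(i)] near its fixed points, $\phi$ acts as a prescribed element $c$ of a
torus $(\R/\Z)^{n-1}$, subject only to the condition that $c$ generates a dense
subgroup;
\item[(ii)] $\phi$ has positive metric entropy for the volume form $\omega^n$, and
no sequence of positive iterates of $\phi$ converges uniformly to the identity;
\item[(iii)] there is a Lagrangian torus $L\subset X$ whose images $\phi^d(L)$,
$d\in\Z$, are pairwise disjoint.
\end{itemize}
\end{theorem}

\begin{remark}
These results do not bear on Conjecture~\ref{conj:CM} itself, beyond showing that
its Hamiltonian hypothesis cannot be replaced by simple connectedness. Our
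K\"ahler classes are not proportional to rational ones. We do not know the answer
to Question~\ref{q:main} for rational symplectic classes, or in real dimension
four.
\end{remark}

The construction is carried out in the next section. It takes as input one
hypothesis about rational elliptic surfaces, Assumption~R, which says that a
rotation defined near a singular fiber extends to a global symplectomorphism. The
circle action itself does not extend. We will show later that each of its
elements does, for a suitable K\"ahler class.

\section{Constructing a pseudo-rotation}\label{sec:main}

We write $J$ for the complex structure of any complex manifold. A real $2$-form
$\eta$ is \emph{positive} on a set of tangent vectors if $\eta(v,Jv)>0$ for each
nonzero $v$ in the set. It is \emph{taming} if it is positive on all tangent
vectors. A closed taming form is symplectic.

We first recall the Tate curve~\cite{Mum}. Consider the smooth toric surface,
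locally of finite type, whose fan consists of the cones over the intervals
$[j,j+1]\times\{1\}$ for $j\in\Z$. If $w$ and $q$ are the coordinates on its
torus, it is covered by charts $\C^2$ with coordinates
\begin{equation}\label{eq:charts}
x_j=wq^{-j},\qquad y_j=q^{j+1}w^{-1},\qquad x_jy_j=q.
\end{equation}
The map $w\mapsto q^3w$ generates a free and properly discontinuous action of
$\Z$ on $\{|q|<1\}$. The quotient $\cT$ is an elliptic fibration over the unit
disk with section $\{w=1\}$. Its fiber over $q\neq0$ is $\C^*/q^{3\Z}$, and its
fiber over $0$ has type $I_3$, a cycle of three rational curves. We write $\cT_r$
for the part over $\{|q|<r\}$. The circle $\R/\Z$ acts holomorphically on $\cT$,
preserving each fiber, by
\[
R_s\colon w\longmapsto e^{2\pi is}w .
\]
This action is free on the smooth fibers.

Over a simply connected open set in the punctured disk, choose a holomorphic
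function $\tau$ with $q^3=e^{2\pi i\tau}$. The formula
\begin{equation}\label{eq:ab}
w=\exp 2\pi i(a+b\tau),\qquad (a,b)\in T^2=(\R/\Z)^2,
\end{equation}
trivializes $\cT$ smoothly, and $R_s$ becomes the translation $a\mapsto a+s$. The
level sets of $(a,b)$ are holomorphic sections. So the kernel of $da\wedge db$ is
a complex complement to the vertical tangent space. It follows that
$(da\wedge db)(v,Jv)\geq0$ for all $v$, with strict inequality for nonzero
vertical $v$.

\begin{definition}
Let $\pi\colon S\to\PP^1$ be a relatively minimal rational elliptic surface with
a section. A \emph{Tate disk} for $S$ is a closed round disk $\Delta\subset\PP^1$
with $0$ in its interior, together with an isomorphism of elliptic fibrations with
section between $S$ over a neighborhood of $\Delta$ and an open part of $\cT$.
The fiber over $0$ is required to correspond to $q=0$.
\end{definition}

The following hypothesis depends on a number $c\in\R/\Z$.

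\begin{assumptionR}
There are a rational elliptic surface $S$ with a Tate disk $\Delta$, a closed
taming form $\omega$ on $S$ whose class is K\"ahler, and a symplectomorphism $\psi$
of $(S,\omega)$, such that over a neighborhood of $\Delta$ the form $\omega$ is
invariant under the circle action and $\psi=R_c$.
\end{assumptionR}

Nothing is assumed about $\psi$ away from $\Delta$. It need not preserve the
fibration there, and it may have many periodic points. We verify Assumption~R for
every $c$ in Proposition~\ref{prop:R}.

Fix $m\geq2$ and put $\TT=(\R/\Z)^m$. Let $c=(c_1,\dots,c_m)\in\TT$ generate a
dense subgroup; equivalently, $1,c_1,\dots,c_m$ are linearly independent over
$\Q$. Suppose that $(S_i,\Delta_i,\omega_i,\psi_i)$ satisfies Assumption~R for
$c_i$. Let $D_i=\PP^1\setminus\Delta_i$, and let $W_i\subset S_i$ be the preimage
of $D_i$. Since $\psi_i$ preserves each fiber over $\Delta_i$, it preserves $W_i$.

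\begin{theorem}\label{thm:glue}
In this situation there are a simply connected projective $(m+1)$-fold $X$ with
nef canonical bundle, trivial if $m=2$, a K\"ahler form $\omega$, and a
pseudo-rotation $\phi$ of $(X,\omega)$ with exactly $\chi(X)=3^m\,m!$ periodic
points. Near these points $\phi$ is the element $c$ of a symplectic $\TT$-action.
Moreover, $X$ contains a $\phi$-invariant open set symplectomorphic to
\[
(W_1,\omega_1)\times\prod_{i=2}^m\,(T^2,A_i\,da_i\wedge db_i),\qquad A_i>0,
\]
on which $\phi$ is the product of $\psi_1$ with the translations
$a_i\mapsto a_i+c_i$.
\end{theorem}

We will form the fiber product of the $S_i$ in such a way that over each point of
$\PP^1$, at most one of the $\psi_i$ fails to be a rotation. Where $\psi_j$ is
uncontrolled, the other factors are translated by irrational amounts, and this
rules out periodic points.

\subsection{Fiber products}
Let $t$ be the affine coordinate on $\PP^1$. In the coordinate $1/t$ each $D_i$ is
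a bounded disk. After composing the projections $S_i\to\PP^1$ with translations in
$1/t$, we may assume that the closures $\overline D_i$ are pairwise disjoint.
Choose slightly larger open disks $D_i'\supset\overline D_i$, whose closures are
still disjoint and miss $0$. Put
\[
B=\bigcap_i\Delta_i=\PP^1\setminus\bigcup_iD_i,\qquad
\overline X=S_1\times_{\PP^1}\dots\times_{\PP^1}S_m\subset S_1\times\dots\times S_m .
\]
Over a neighborhood of $B$, the $m$ circle actions give a holomorphic action of
$\TT$ on $\overline X$. Over any point other than $0$, at most one of the $S_i$
has a singular fiber. Hence $\overline X$ is smooth away from the fiber over $0$.

\begin{proposition}\label{prop:res}
There are a projective manifold $X$ and a morphism $p\colon X\to\overline X$,
which is an isomorphism over $\PP^1\setminus\{0\}$, with the following properties.
Let $\pi\colon X\to\PP^1$ be the projection.
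\begin{itemize}
\item[(i)] $X$ is simply connected and $K_X=\pi^*\mathcal O(m-2)$.
\item[(ii)] The action of $\TT$ lifts to $X$ over a neighborhood of $B$, where it
has exactly $3^m\,m!$ fixed points. This number is $\chi(X)$.
\item[(iii)] For any small disk about $0$, there is a closed $\TT$-invariant real
$(1,1)$-form $\nu$ on $X$, supported over that disk, which is positive on
$\ker dp$.
\end{itemize}
\end{proposition}

In (iii), $p$ is regarded as a map to the manifold $\prod_iS_i$. The proof is
given in \S\ref{sec:res}.

\subsection{Flattening the symplectic form}
We will use the following elementary fact several times. It underlies Thurston's
construction of symplectic forms on fiber bundles~\cite{Thu}.

\begin{lemma}\label{lem:thurston}
Let $\alpha$ and $\beta$ be real $2$-forms on a complex manifold, and let $C$ be a
compact subset. Suppose that at all points of $C$ we have $\alpha(v,Jv)\geq0$, and
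that $\beta$ is positive on the vectors with $\alpha(v,Jv)=0$. Then
$K\alpha+\beta$ is taming on $C$ for all large $K$. The same holds for compact
families of such data.
\end{lemma}

\begin{proof}
On the compact space of unit vectors over $C$, the function $\beta(v,Jv)$ is
positive on a neighborhood of the zero set of $\alpha(v,Jv)$. Outside this
neighborhood, $\alpha(v,Jv)$ has a positive lower bound.
\end{proof}

Let $A_i>0$ be the $\omega_i$-area of a fiber of $S_i$. For $i\neq j$, the disk
$D_j'$ lies in $\Delta_i\setminus\{0\}$. So~\eqref{eq:ab} identifies $S_i|_{D_j'}$
with $D_j'\times T^2$, with fiber coordinates $(a_i,b_i)$. This space has $b_2=1$,
and therefore
\[
\omega_i-A_i\,da_i\wedge db_i=d\lambda_{ij}
\]
on it, for some $1$-form $\lambda_{ij}$. By averaging, we may take $\lambda_{ij}$
invariant under the circle action. Choose functions $\chi_j\colon\PP^1\to[0,1]$,
compactly supported in $D_j'$ and equal to $1$ near $\overline D_j$. Define closed
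forms on the surfaces $S_i$ by
\[
\eta_i=\omega_i-\sum_{j\neq i}d(\chi_j\lambda_{ij}).
\]
Then $\eta_i$ is cohomologous to $\omega_i$, and is circle invariant over a
neighborhood of $\Delta_i$. It agrees with $\omega_i$ over $D_i'$ and near the
fiber over $0$. It agrees with $A_i\,da_i\wedge db_i$ over a neighborhood of
$\overline D_j$ for $j\neq i$.

Let $C\subset\PP^1$ be the closure of the set where some $\chi_j$ lies strictly
between $0$ and $1$. It is a compact subset of the interior of $B$ which misses
$0$. Choose a nonnegative $2$-form $\sigma$ on $\PP^1$ which is positive on $C$
and supported in the interior of $B$. Take $\nu$ as in
Proposition~\ref{prop:res}(iii), supported over the interior of $B$, and set
\begin{equation}\label{eq:Omega}
\Omega=p^*(\eta_1+\dots+\eta_m)+K\pi^*\sigma+\epsilon\nu .
\end{equation}

\begin{lemma}\label{lem:kahler}
If $K$ is large, and then $\epsilon>0$ is small, $\Omega$ is symplectic and
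$(X,\Omega)$ is symplectomorphic to $X$ with a K\"ahler form.
\end{lemma}

\begin{proof}
Write $\Omega'=p^*\sum\eta_i+K\pi^*\sigma$. We claim that for large $K$ we have
$\Omega'(v,Jv)>0$ whenever $dp(v)\neq0$. Write $dp(v)=(v_1,\dots,v_m)$. There are
three cases, according to the position of the base point in $\PP^1$.

Suppose that all $\chi_j$ vanish near the base point. Then $\eta_i=\omega_i$ for
all $i$, and the claim is clear.

Suppose that $\chi_j=1$ near the base point. Then $\eta_j=\omega_j$ is taming, and
$\eta_i=A_i\,da_i\wedge db_i$ for $i\neq j$. Every term of $\Omega'(v,Jv)$ is
nonnegative. If the sum vanishes, then $v_j=0$. This forces each $v_i$ to be
vertical, and then $v_i=0$.

In the remaining case the base point lies in $C$. As $d\chi_j$ vanishes on vertical
vectors, the restriction of $\eta_i$ to a fiber over $C$ is a convex combination of
positive area forms. So $p^*\sum\eta_i$ is positive on $\ker d\pi$ over $C$.
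Lemma~\ref{lem:thurston}, with $\alpha=\pi^*\sigma$, proves the claim.

Now apply Lemma~\ref{lem:thurston} with $\alpha=\Omega'$ and $\beta=\nu$. It shows
that $\Omega$ is taming for small $\epsilon$. Let $\kappa_i$ be a K\"ahler form on
$S_i$ cohomologous to $\omega_i$. By the same lemma, the closed $(1,1)$-form
\[
\omega=p^*(\kappa_1+\dots+\kappa_m)+K\pi^*\sigma+\epsilon\nu
\]
is K\"ahler for small $\epsilon$. The forms $\Omega$ and $\omega$ are cohomologous,
and the segment joining them consists of taming forms. Moser's theorem completes
the proof.
\end{proof}

\subsection{Matching the local maps}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
By Proposition~\ref{prop:res} and Lemma~\ref{lem:kahler}, it suffices to construct
$\phi$ on $(X,\Omega)$.

Over a neighborhood of $B$, each term in~\eqref{eq:Omega} is $\TT$-invariant.
There we let $\phi$ be the action of $c\in\TT$.

Over a small neighborhood $U_j$ of $\overline D_j$, the forms $\sigma$ and $\nu$
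vanish. The trivializations~\eqref{eq:ab} give a symplectomorphism
\begin{equation}\label{eq:product}
\bigl(\pi^{-1}(U_j),\Omega\bigr)\cong
\bigl(S_j|_{U_j},\omega_j\bigr)\times
\prod_{i\neq j}\bigl(T^2,A_i\,da_i\wedge db_i\bigr).
\end{equation}
The map $\psi_j$ preserves $S_j|_{U_j}$, because it preserves $W_j$ and each fiber
over $\Delta_j$. On~\eqref{eq:product} we let $\phi$ be the product of $\psi_j$
with the translations $a_i\mapsto a_i+c_i$.

The two definitions agree over a neighborhood of $U_j\cap B$, since $\psi_j$ is
$R_{c_j}$ there. So they define a symplectomorphism $\phi$ of $X$, which preserves
$\pi^{-1}(B)$ and each $\pi^{-1}(D_j)$. The last assertion of the theorem
is~\eqref{eq:product} for $j=1$.

There is no periodic point over $D_j$. Indeed, since $m\geq2$ there is some
$i\neq j$, and $\phi^d$ changes $a_i$ by $dc_i$, which is nonzero in $\R/\Z$ for
$d\neq0$.

For $d\neq0$ the element $dc$ generates a dense subgroup of $\TT$. Thus a point
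over $B$ is fixed by $\phi^d$ if and only if it is fixed by $\TT$. There are
$3^m\,m!$ such points, and they lie over $0$. Since they are isolated fixed points
of a compact torus, the weights $\mu\in\Z^m$ on their tangent spaces are nonzero.
The eigenvalues of $D\phi^d$ are the numbers $\exp(\pm2\pi id\langle\mu,c\rangle)$.
These lie on the unit circle and differ from $1$.
\end{proof}

\subsection{Applicability and comparisons with other approaches}
For $m=2$, the manifold $X$ is one of Schoen's Calabi--Yau threefolds~\cite{Sch}.
Products of copies of it give simply connected examples with trivial canonical
bundle in every dimension divisible by three. For $m>2$ our manifolds have Kodaira
dimension one.

Known constructions of Hamiltonian pseudo-rotations start from a circle or torus
action, possibly followed by the Anosov--Katok method; see~\cite{GG18}. Here the
$i$-th circle acts only over $\Delta_i$. Such systems of overlapping local actions
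are familiar from the collapsing theory of Cheeger--Gromov~\cite{CG}.

The use of irrational periods of a symplectic form to exclude closed orbits goes
back to Zehnder~\cite{Zeh} and Herman~\cite{Her}. Usher~\cite{Ush} used it to find
aperiodic hypersurfaces in many simply connected manifolds, including elliptic
surfaces. Those results control the dynamics on an open subset. For
Theorem~\ref{thm:glue} we need control everywhere. This is why the local rotations
have to be extended over the whole of each $S_i$.

\subsection{Organization}
Section~\ref{sec:res} resolves the fiber product and proves
Proposition~\ref{prop:res}. In \S\ref{sec:pencil} we verify Assumption~R by moving
two base points of a pencil of cubics. Section~\ref{sec:proofs} deduces the
results stated in the introduction. The appendix contains a version of Tate
uniformization with parameters.

\section{Resolving the fiber product}\label{sec:res}

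We use standard toric geometry~\cite{Ful}. Small resolutions of products of
semistable curves are well known; compare~\cite{GS,Sch}. We give the details, since
we need equivariance and the number of fixed points.

\subsection{The toric model}
Work over a small disk $\{|t|<\rho\}$. The Tate coordinate $q_i$ of $S_i$ is $t$
times a unit. So the functions~\eqref{eq:charts} change only by units if $q_i$ is
replaced by $t$. Hence, over this disk, $\overline X$ has a $\Z^m$-cover which is
the subset $\{|t|<\rho\}$ of a toric variety with torus coordinates
$(w_1,\dots,w_m,t)$. Its fan consists of the cones over the unit cubes of
$\R^m\times\{1\}$ and their faces. The chart of a cube is
\[
\{x_1y_1=\dots=x_my_m\}\subset\C^{2m}.
\]
The group $\TT$ rotates the $w_i$.

The deck transformation $w_i\mapsto q_i^3w_i$ is the composition of two maps. One is
the toric automorphism which translates the cubes by $3e_i$. The other is the
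action of an element of the torus depending holomorphically on $t$. Therefore any
$3\Z^m$-periodic subdivision of the cubes defines a $\TT$-equivariant modification
of $\overline X$ along the fiber over $0$.

For $k\in\Z$ let $\bar k\in\{0,1,2\}$ be its residue modulo $3$. Define a
$3\Z^m$-periodic function on $\Z^m$ by
\[
f(k_1,\dots,k_m)=\sum_{i<j}\bar k_i\bar k_j .
\]
Identify each interval $[k,k+1]$ isometrically with $[0,1]$, sending the endpoint
of smaller residue to $0$. This gives coordinates $s_i\in[0,1]$ on each unit cube,
compatible along common faces. At the vertices of a cube,
$\bar k_i=\alpha_i+\beta_is_i$ with $\beta_i\in\{1,2\}$. Also $s_is_j=\min(s_i,s_j)$
at the vertices. So there $f$ agrees with
\begin{equation}\label{eq:concave}
(\text{an affine function})+\sum_{i<j}\beta_i\beta_j\min(s_i,s_j).
\end{equation}
The function~\eqref{eq:concave} is concave on the cube. Its maximal domains of
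linearity are the $m!$ unimodular simplices determined by the orderings of the
$s_i$. These simplices form a periodic triangulation of $\R^m$. Let
$p\colon X\to\overline X$ be the corresponding modification.

\subsection{Properties of the resolution}

\begin{proof}[Proof of Proposition~\ref{prop:res}]
The space $X$ is smooth because the simplices are unimodular. The triangulation
has no new vertices and subdivides no edge of a cube. So $p$ contracts no divisor,
and it is an isomorphism over the points of $\overline X$ at which at most one
coordinate is a node of the central fiber.

By~\eqref{eq:concave}, the toric divisor with coefficients $f(k)$ is relatively
ample, for the appropriate choice of overall sign. It descends to a $p$-ample
divisor $G$ on $X$, supported on $\pi^{-1}(0)$. Since $\overline X$ is projective,
so is $X$.

(i) The relative dualizing sheaf of each $S_i\to\PP^1$ is the pullback of
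$\mathcal O(1)$. So the dualizing sheaf of $\overline X$ is the pullback of
$\mathcal O(m-2)$. As $p$ contracts no divisor, $K_X=\pi^*\mathcal O(m-2)$.

The sections of the $S_i$ pass through smooth points of the fibers. They give a
section of $\pi$. They also give an embedding of each $S_j$ in $X$, by using the
sections in the other factors. Let $P\subset\PP^1$ be the set of regular values
of $\pi$. The group $\pi_1(\pi^{-1}(P))$ surjects onto $\pi_1(X)$. It is generated
by loops in the section and by loops in the elliptic factors of a smooth fiber.
Each of these loops lies in a copy of $\PP^1$ or of some $S_j$, and these spaces
are simply connected. Hence $\pi_1(X)=1$.

(ii) The action of $\TT$ is free over $B\setminus\{0\}$. As $\TT$ is connected, its
fixed points over $0$ are the images of its fixed points in the cover. The complex
torus $\{t=1\}\cong(\C^*)^m$ acts transitively on each toric orbit in $\{t=0\}$. So
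these fixed points are the zero-dimensional orbits. They correspond to the maximal
simplices, of which there are $3^m\,m!$ modulo $3\Z^m$.

Each fiber over $\PP^1\setminus\{0\}$ has a smooth elliptic curve as a factor, and
so has Euler characteristic zero. Thus $\chi(X)=\chi(\pi^{-1}(0))$, which equals
the number of $\TT$-fixed points.

(iii) Choose an ample line bundle $\mathcal L$ on $\prod S_i$ such that
$p^*\mathcal L\otimes\mathcal O(G)$ is ample. Subtracting curvature forms gives a
Hermitian metric on $\mathcal O(G)$ whose curvature form is positive on $\ker dp$.
The bundle $\mathcal O(G)$ is canonically trivial away from $\pi^{-1}(0)$, and there
$\ker dp=0$. So we may change the metric away from $\pi^{-1}(0)$, without losing
this positivity, until it is the trivial metric outside the preimage of a small
disk. Let $\nu$ be the average of its curvature form under $\TT$. Since $\TT$ acts
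holomorphically and preserves $\ker dp$, this form has the required properties.
\end{proof}

\section{Rotations as monodromies of pencils of cubics}\label{sec:pencil}

\subsection{A loop of rational elliptic surfaces}
For $4/5<|u|<5/4$, consider the cubic form
\[
G_u=(x-uy)(x-2u^{-1}y)(x-3y)+z^3 .
\]
It restricts to $z^3-6y^3$ on $\{x=0\}$ and to $x^3+z^3$ on $\{y=0\}$. On $\{z=0\}$
it has the three distinct roots $x/y=u,\ 2/u,\ 3$. Hence it meets the triangle
$\{xyz=0\}$ transversely in nine points. The surface
\[
S_u=\{xyz=t\,G_u\}\subset\PP^2\times\PP^1
\]
is the blowup of $\PP^2$ at these points. It is a rational elliptic surface with a
fiber of type $I_3$ over $t=0$. Let $O$ and $E$ be the exceptional curves over
$(3:1:0)$ and $(u:1:0)$. Both are sections, and we take $O$ as the zero section.

Put $u=v^6$ and $v=e^{2\pi i\theta}$. The surfaces $S_u$ form a smooth fiber bundle
\[
\cS\longrightarrow S^1=\R/\Z\ni\theta
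\]
with fiber $S=S_1$ over $\theta=0$. The sections $O$ and $E$ sweep out cooriented
submanifolds $\mathcal O,\mathcal E\subset\cS$ of codimension two. By
Lemma~\ref{lem:tate}, for small $r$ there is an open embedding over $S^1$
\begin{equation}\label{eq:embed}
\cT_r\times S^1\hookrightarrow\cS
\end{equation}
which, for each $\theta$, is an isomorphism of elliptic fibrations onto a
neighborhood of the $I_3$ fiber, taking $\{w=1\}$ to $O$.

Fix a small $q_0\neq0$. Let $F$ be the fiber of $\cT_r$ over $q_0$, with
coordinates $(a,b)$ as in~\eqref{eq:ab}. Consider the $2$-torus
\[
\Sigma=\{a=0\}\times S^1\subset F\times S^1 .
\]

\begin{lemma}\label{lem:winding}
We have $\mathcal O\cdot\Sigma=0$ and $\mathcal E\cdot\Sigma=\pm6$.
\end{lemma}

\begin{proof}
Both $O$ and $E$ meet the component $\{z=0\}$ of the $I_3$ fiber. On this component
minus the nodes, $w$ and $x/y$ are both isomorphisms onto $\C^*$, and $w=1$ where
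$x/y=3$. So $w=(x/3y)^{\pm1}$, and $E$ meets this component at $w=(v^6/3)^{\pm1}$.
By continuity, for small $q_0$ the points $E\cap F$ are given by a loop
$\theta\mapsto w(\theta)\in\C^*$ of winding number $\pm6$.

In the $3$-torus $F\times S^1$ with coordinates $(a,b,\theta)$, the submanifolds
$\mathcal E$ and $\mathcal O$ therefore cut out transversely circles in the classes
$(\pm6,0,1)$ and $(0,0,1)$. Their intersection numbers with $\{a=0\}$ are $\pm6$
and $0$.
\end{proof}

\subsection{Normalizing the symplectic connection}

\begin{proposition}\label{prop:R}
Assumption~R holds for every $c\in\R/\Z$.
\end{proposition}

\begin{proof}
Let $\Theta_{FS}$ be the pullback to $\cS$ of the Fubini--Study form in the class
$H=c_1(\mathcal O(1,1))$ on $\PP^2\times\PP^1$. Let $\beta$ be a closed $2$-form on
$\cS$ Poincar\'e dual to $\mathcal E-\mathcal O$, and put
\[
\Theta_0=\Theta_{FS}+\delta\beta .
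\]
For all sufficiently small real $\delta$, this form is taming on every fiber of
$\cS\to S^1$, and its class $H+\delta(E-O)$ on $S$ is K\"ahler. It has integral $3$
over $F$. By Lemma~\ref{lem:winding},
\begin{equation}\label{eq:period}
\int_\Sigma\Theta_0=h\pm6\delta,
\end{equation}
where $h\in\Z$ and the sign do not depend on $\delta$.

Let $\omega_{\cT}$ be the average under the circle action of the restriction of
$\Theta_0$ to $\cT_r\times\{0\}$. It is closed, taming, and cohomologous to this
restriction. Let $\xi$ generate the circle action, and put
$\vartheta=\iota_\xi\omega_{\cT}$. This $1$-form is closed. Its integral over the
circle $\{a=0\}\subset F$ is $\pm\int_F\omega_{\cT}=\pm3$. As $\cT_r$ retracts onto
the $I_3$ fiber, $H^1(\cT_r;\R)$ is one-dimensional, and so it is spanned by
$[\vartheta]$. By the K\"unneth formula there are $\gamma\in\R$ and a $1$-form
$\lambda$ on $\cT_r\times S^1$ with
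\[
\Theta_0-d\lambda=\omega_{\cT}+\gamma\,\vartheta\wedge d\theta .
\]
Integrating over $\Sigma$ and using~\eqref{eq:period}, we find
\begin{equation}\label{eq:gamma}
3\gamma=\pm(h\pm6\delta).
\end{equation}

Choose a function $\chi(q)$ with values in $[0,1]$, compactly supported in
$\{|q|<r\}$ and equal to $1$ near $0$. Choose a nonnegative $2$-form $\sigma$,
compactly supported in $\{0<|q|<r\}$, which is positive on the closure of
$\{0<\chi<1\}$. Using~\eqref{eq:embed} and extension by zero, define a closed form
on $\cS$ by
\[
\Theta=\Theta_0-d(\chi\lambda)+K\,q^*\sigma .
\]
Where $\chi$ is locally equal to $0$ or $1$, this form is taming on the fibers of
$\cS\to S^1$. Over the closure of $\{0<\chi<1\}$, its restriction to each elliptic
curve is the positive form $(1-\chi)\Theta_0+\chi\omega_{\cT}$. By
Lemma~\ref{lem:thurston}, $\Theta$ is taming on every fiber of $\cS\to S^1$ once
$K$ is large.

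Let $\omega=\Theta|_S$. Its class is the sum of a K\"ahler class and a positive
multiple of the nef class of an elliptic fiber, so it is K\"ahler. The kernel of
$\Theta$ is a line field transverse to the fibers of $\cS\to S^1$. Its return map
$\psi_0$ is a symplectomorphism of $(S,\omega)$.

For some $r'>0$, we have $\Theta=\omega_{\cT}+\gamma\,\vartheta\wedge d\theta$ on
$\cT_{r'}\times S^1$. Since $\vartheta(\xi)=0$, on this set
\[
\iota_{\partial_\theta+\gamma\xi}\,\Theta=\gamma\vartheta-\gamma\vartheta=0 .
\]
Thus on $\cT_{r'}$ the form $\omega$ is circle invariant and $\psi_0=R_\gamma$. Let
$\Delta$ be a closed round disk about $t=0$ inside $\{|q|<r'\}$.

By~\eqref{eq:gamma}, the map $\psi_0^{3k}$ equals $R_{\pm6k\delta}$ on $\cT_{r'}$,
with a sign independent of $\delta$ and $k$. Given $c$, lift it to $\R$, and take
$k$ so large that $\delta=\pm c/6k$ is allowed. Then $\psi=\psi_0^{3k}$ satisfies
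Assumption~R.
\end{proof}

\begin{remark}
Equation~\eqref{eq:gamma} shows where the irrationality of the K\"ahler class
enters. The rotation angle is governed by the difference between the areas of the
sections $E$ and $O$, measured against the area of a fiber.
\end{remark}

\section{Periodic points, Floer cohomology and entropy}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:glue} with $m=n-1$, using Proposition~\ref{prop:R} for each
$c_i$. For $n=3$, simple connectedness gives $h^{0,1}(X)=0$. Serre duality then
gives $h^{0,2}(X)=0$, so $X$ is a strict Calabi--Yau threefold.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:floer}]
(i) A nonzero genus zero Gromov--Witten invariant with a point constraint would
give a rational curve through every point of $X$. This is impossible because $K_X$
is nef. A symplectic circle action on a simply connected manifold is Hamiltonian.
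By~\cite{McD}, a closed symplectic manifold with a nontrivial Hamiltonian circle
action is uniruled.

(ii) Fixed point Floer cohomology~\cite{DS} is defined here over a Novikov field by
the methods of~\cite{HS}, since $c_1(X)=0$. At each of the $18$ fixed points,
\[
\det(1-D\phi^d)=\prod_\mu\bigl|1-e^{2\pi id\langle\mu,c\rangle}\bigr|^2>0 .
\]
So all generators of the Floer complex are even, and the differential vanishes. If
$\phi^d$ were symplectically isotopic to the identity, it would be Hamiltonian. Its
Floer cohomology would then be $H^*(X)$~\cite{HS}, which has odd classes since
$h^{3,0}(X)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
Part (i) holds because $c$ is arbitrary in Theorem~\ref{thm:glue} and
Proposition~\ref{prop:R}.

For (ii), note that Assumption~R is unaffected if $\psi_1$ is composed with a
symplectomorphism compactly supported in $W_1$. The set $W_1$ is connected. So any
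two germs of symplectic embeddings of a ball in $W_1$ differ by a compactly
supported Hamiltonian diffeomorphism. We may therefore assume that $\psi_1$ is the
identity on a small Darboux ball.

Katok~\cite{Kat} constructed an area-preserving Bernoulli diffeomorphism $g$ of a
closed disk $\mathbb D\subset\R^2$, with positive entropy, which is infinitely
tangent to the identity along the boundary. Extend $g$ by the identity. It is then
generated by a compactly supported Hamiltonian $H_s(z_1)$ on $\R^2$. Let
$\varrho(z_2)$ be compactly supported and equal to $1$ near $\mathbb D$. The
time-one map of $H_s(z_1)\varrho(z_2)$ is a compactly supported symplectomorphism
of $\R^4$, equal to $g\times\mathrm{id}$ on $\mathbb D\times\mathbb D$. Rescale it
to fit in our Darboux ball, and compose it with $\psi_1$.

By the last assertion of Theorem~\ref{thm:glue}, the resulting $\phi$ has an
invariant set $\mathbb D\times\mathbb D\times(T^2)^{m-1}$ of positive volume, on
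which $g$ is a measure-preserving continuous factor. So $\phi$ has positive metric
entropy. Since $g$ is mixing, no sequence of positive iterates of $g$ converges
uniformly to the identity. The same is then true of $\phi$.

For (iii), take a Lagrangian torus $L_0$ in a Darboux ball of $W_1$, and let
\[
L=L_0\times\{a_2=\dots=a_m=0\}\subset W_1\times(T^2)^{m-1}.
\]
The image $\phi^d(L)$ lies in $\{a_2=dc_2\}$, and these sets are pairwise disjoint.
\end{proof}

\appendix

\section{Tate uniformization with parameters}

The following is an analytic form of the uniqueness of the Tate curve;
compare~\cite[Ch.~VII]{DR}.

\begin{lemma}\label{lem:tate}
For small $r$ there is an annular neighborhood $V$ of $\{|v|=1\}$ and a holomorphic
open embedding over $V$ of $\cT_r\times V$ into the total space of the family
$\{S_{v^6}\}_{v\in V}$. For each $v$, it is an isomorphism of elliptic fibrations
onto a neighborhood of the fiber $t=0$, and it takes $\{w=1\}$ to $O$.
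\end{lemma}

\begin{proof}
Work over $\{|t|<\rho\}\times U$, where $U$ is a thin annulus around $\{|u|=1\}$ and
$\rho$ is small. Contracting the fiber components which miss $O$ gives a Weierstrass
model. Every holomorphic line bundle on the base is trivial, so this model has the
form
\[
Y^2=4X^3-g_2(t,u)X-g_3(t,u).
\]
The fibers over $t=0$ have type $I_3$. After shrinking, $g_2$ and $g_3$ are
therefore units, and $1/j$ is $t^3$ times a unit.

The Weierstrass model $\mathcal W$ of $\cT$ has coefficients $g_2',g_3'$ which are
holomorphic functions of $Q=q^3$, nonzero at $Q=0$. Its $j$-invariant satisfies
$1/j=Q+O(Q^2)$. So there is a unique small holomorphic function $Q(t,u)$ for which
the two $j$-invariants agree, and it is $t^3$ times a unit.

After the substitution $u=v^6$, every unit on the base has a cube root and a square
root. We can thus choose $q(t,v)$ and $\ell(t,v)$ with
\[
q^3=Q,\qquad \ell^2=\frac{g_3\,g_2'(Q)}{g_2\,g_3'(Q)} .
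\]
The functions $(q,v)$ are coordinates near $\{t=0\}$. Equality of the $j$-invariants
means $g_2^3/g_3^2=g_2'^3/g_3'^2$, and this gives $g_2=\ell^4g_2'$ and
$g_3=\ell^6g_3'$. Hence the Weierstrass model of our family over
$\{|q|<r\}\times V$ is isomorphic to $\mathcal W_r\times V$, where $\mathcal W_r$ is
the part of $\mathcal W$ over $\{|q|<r\}$.

We obtain a holomorphic map from the corresponding part of our family to
$\mathcal W_r\times V$. For each $v$, it is the minimal resolution of the unique
singular point $o\in\mathcal W_r$, which has type $A_2$. The minimal resolution of
such a point is its blowup, and the maximal ideal pulls back to the ideal of the
reduced exceptional curve. In particular $\cT_r$ is the blowup of $\mathcal W_r$
at $o$.

Let $\mathcal C$ be the reduced divisor in our family swept out by the two
exceptional curves. The pullback of the ideal of $\{o\}\times V$ is contained in the
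ideal of $\mathcal C$, and generates it on each slice $v=\mathrm{const}$. By
Nakayama's lemma the two ideals are equal. So our map lifts holomorphically to the
blowup $\cT_r\times V$. The lift is an isomorphism on each slice, and hence an
isomorphism. Its inverse is the required embedding.
\end{proof}

\end{document}
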